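\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\HH{{\mathcal H}}
\def\f{{\mathfrak f}}
\def\eps{\varepsilon}
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\diam{\mathrm{diam}}
\def\vol{\mathrm{vol}}
\def\Hom{\mathrm{Hom}}
\def\Lie{\mathrm{Lie}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{sect}[thm]{}

\begin{document}

\title[Jordan groups]{Jordan groups and almost Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Jordan's theorem has no uniform analogue for isometry groups of simply connected almost Ricci-flat manifolds. Every finite Heisenberg group is the fundamental group of a closed $10$-manifold with diameter less than $1$ and with Ricci curvature arbitrarily close to zero. Away from finitely many primes, the same holds for every finite metabelian nilpotent group, in a dimension that depends only on the number of generators and the nilpotency class. Thus the Fukaya--Yamaguchi problem has a negative answer under arbitrarily tight two-sided Ricci bounds, even if commutativity is weakened to nilpotency of any fixed class.
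\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\TT^k=\R^k/\Z^k$, and the fundamental group of a compact torus $T$ is viewed as a lattice in $\Lie(T)$. The Heisenberg group $\HH_m$ is the group of upper unitriangular $3\times3$ matrices over $\Z/m\Z$. The curvature tensor and the Ricci tensor of a Riemannian manifold are denoted by $\Rm$ and $\Ric$. Given $\eps>0$, we call a closed connected Riemannian manifold $M$ {\sl $\eps$-Ricci-flat} if
$$\diam(M)<1,\qquad \max_M|\Ric|<\eps,\qquad \frac{1}{\vol(M)}\int_M|\Rm|<\eps.$$
Usually only the first two inequalities are required. Since our theorems are existence statements, the third one makes them stronger.

\begin{defn}[Popov \cite{Popov}]
A group is {\sl Jordan} if, for some integer $J$, each of its finite subgroups has a normal abelian subgroup of index at most $J$. A family of groups is {\sl uniformly Jordan} if one $J$ serves all its members.
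\end{defn}

\begin{rem}
Automorphism groups of complex projective varieties are Jordan. This was proved by Zarhin for surfaces \cite{Zarhin2} and by Meng and Zhang in general \cite{MZ}. The standard obstruction to the Jordan property comes from theta groups, which contain the groups $\HH_m$. They were used by Zarhin for birational automorphisms of elliptic ruled surfaces \cite{Zarhin1}, and then by Csik\'os, Pyber and Szab\'o for diffeomorphisms of these surfaces \cite{CPS}. For birational automorphisms of a fixed complex variety nothing worse happens: finite subgroups are nilpotent of class at most two, up to bounded index \cite{Guld}.
\end{rem}

Jordan's theorem itself is a statement about isometries of the round sphere. Fukaya and Yamaguchi \cite{FY} conjectured that the fundamental group of an $n$-manifold of nonnegative sectional curvature has an abelian subgroup of index at most $C(n)$. For almost nonnegative sectional curvature, Kapovitch, Petrunin and Tuschmann \cite{KPT} conjectured that there is a nilpotent subgroup of index at most $C(n)$ whose torsion is central. For finite groups both conjectures predict a uniform Jordan property. See \cite{BB,Wiemeler} for recent accounts.

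Under a lower bound on Ricci curvature, Kapovitch and Wilking \cite{KW} proved the following. There are $\eps(n)>0$ and $C(n)$ such that the fundamental group of a closed $n$-manifold with $\diam\le1$ and $\Ric>-\eps(n)$ has a subgroup of index at most $C(n)$ that is nilpotent of class at most $n$ and is generated by $n$ elements. Recently Bru\`e, Naber and Semola \cite{BNS} showed that ``nilpotent'' cannot be replaced here by ``abelian'', even for positive Ricci curvature.

One might hope that two-sided bounds restore the Jordan property. Our main result shows that they do not, however tight they are, and that groups of every nilpotency class survive.

\begin{thm}
\label{main}
For all positive integers $r,c$ there are positive integers $n(r,c)$ and $N(r,c)$ with the following property. Let $G$ be a finite metabelian nilpotent group of class at most $c$ that is generated by $r$ elements and has order prime to $N(r,c)$. Then for every $\eps>0$ there is an $\eps$-Ricci-flat manifold $M$ of dimension $n(r,c)$ with $\pi_1(M)\cong G$.
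\end{thm}

In class two no restriction on the order is needed.

\begin{thm}
\label{two}
Let $\eps>0$.
\begin{itemize}
\item[(i)] For every $m$, the group $\HH_m$ is the fundamental group of an $\eps$-Ricci-flat manifold of dimension $10$.
\item[(ii)] Every nilpotent group of class at most two with $r$ generators, finite or not, is the fundamental group of an $\eps$-Ricci-flat manifold whose dimension depends only on $r$.
\end{itemize}
\end{thm}

\begin{rem}
\label{cover}
A connected $q$-sheeted covering of an $\eps$-Ricci-flat manifold has diameter less than $2q$. After rescaling, it is therefore $4q^2\eps$-Ricci-flat.
\end{rem}

\begin{cor}
\label{jordan}
Let $\eps>0$.
\begin{itemize}
\item[(i)] The isometry groups of simply connected $\eps$-Ricci-flat $10$-manifolds are not uniformly Jordan.
\item[(ii)] For all $c$ and $J$, some simply connected $\eps$-Ricci-flat manifold of dimension $n(2,c)$ has a free isometric action of a finite group all of whose subgroups of index at most $J$ have nilpotency class $c$.
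\end{itemize}
\end{cor}

\begin{proof}[Proof of Corollary \ref{jordan}]
Take a prime $p>\max(J,c,N(2,c))$. Let $G=(\Z/p\Z)^c\rtimes\Z/p\Z$, where a generator of $\Z/p\Z$ acts by a single unipotent Jordan block. This is a metabelian $p$-group of class $c$ with two generators, and it has no proper subgroup of index at most $J$. Apply Theorem \ref{main} with $\eps/(4|G|^2)$ in place of $\eps$, and pass to the universal covering using Remark \ref{cover}. This proves (ii). The same argument with $\HH_p$ and Theorem \ref{two}(i) proves (i).
\end{proof}

\begin{rems}
\begin{itemize}
\item[(i)] We do not settle the conjectures of \cite{FY,KPT}: the sectional curvature of our examples is small in the mean, but not pointwise. We also do not treat groups that are not metabelian.
\item[(ii)] Our metrics are not exactly Ricci-flat. By Yau's theorem, a finite automorphism group of a Calabi--Yau manifold preserves a Ricci-flat metric. Corollary \ref{jordan} shows that a uniform Jordan bound for such groups cannot be derived from the smallness of the Ricci tensor alone.
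\end{itemize}
\end{rems}

We build $M$ from a Kummer surface by a sequence of torus bundles with very short fibers. The bundles degenerate along submanifolds of codimension three, where they are modeled on Taub--NUT space. Gluing small Ricci-flat models into a collapsing manifold goes back to Anderson \cite{Anderson}. The use of Taub--NUT points to change the Euler class of a nilmanifold along a neck is taken from the four-dimensional work of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}. Here we use such degenerations to remove an entire normal subgroup of a nilpotent group, one central layer at a time. Removing different subgroups on the two sides of a neck creates noncentral torsion.

Section \ref{nil} singles out the submanifolds of nilmanifolds along which we are able to degenerate. Section \ref{monopoles} contains the curvature estimates, and Section \ref{kummer} the global construction. Theorems \ref{main} and \ref{two} are proved in Section \ref{final}. The facts about free metabelian groups that are needed there are established in Section \ref{group}.

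\section{Nilmanifolds}
\label{nil}

\begin{sect}
\label{tower}
By a {\sl filtered lattice} we mean a group $\Gamma$ with a central series
$$\Gamma=\Gamma_1\supset\Gamma_2\supset\dots\supset\Gamma_{c+1}=\{1\}$$
whose quotients $\Lambda_j=\Gamma_j/\Gamma_{j+1}$ are free abelian of finite rank. The sum of these ranks is denoted by $h(\Gamma)$.

Let $N_j$ be the compact nilmanifold with fundamental group $\Gamma/\Gamma_{j+1}$ (see \cite[Ch.~II]{Rag}), and put $T_j=(\Lambda_j\otimes\R)/\Lambda_j$. Then $N_0$ is a point, $N_1=T_1$, and $N_j\to N_{j-1}$ is a principal $T_j$-bundle. A homomorphism $\lambda:\Lambda_j\to\Z$ determines an associated circle bundle on $N_{j-1}$. We write $e(\lambda)\in H^2(N_{j-1},\Z)$ for its Euler class.

We fix an invariant flat metric $h_j$ on each $T_j$.
\end{sect}

\begin{defn}
\label{straight}
A closed cooriented submanifold $Z\subset N_j$ of codimension two is {\sl straight} in the following two cases.
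\begin{itemize}
\item[(i)] $j=1$ and $Z$ is a subtorus.
\item[(ii)] $j\ge2$ and $Z=b^{-1}(0)$. Here $b:W\to\R/\Z$ is a smooth function on the preimage $W\subset N_j$ of a codimension one subtorus of $N_1$, and
$$b(\tau\cdot w)=\chi(\tau)+b(w)\qquad(\tau\in T_j,\ w\in W)$$
for a nontrivial character $\chi:T_j\to\R/\Z$.
\end{itemize}
We call $\Gamma$ {\sl admissible} if every $e(\lambda)$ is a finite sum of classes dual to straight submanifolds. Repetitions and both coorientations are allowed.
\end{defn}

\begin{rem}
\label{classTwo}
If $c\le2$ then $\Gamma$ is admissible, because the second integral cohomology group of a torus is generated by the classes of its codimension two subtori.
\end{rem}

\begin{lem}
\label{product}
Let $Z\subset N_j$ be straight. There are connections $\theta_i$ on the bundles $N_i\to N_{i-1}$, $1\le i\le j$, with the following property. For all positive $\ell_1,\dots,\ell_j$, in the metric
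$$\sum_{i=1}^j\ell_i^2\,h_i(\theta_i,\theta_i)$$
on $N_j$, some neighborhood of $Z$ is the Riemannian product of $Z$ and a flat disc.
\end{lem}

\begin{proof}
The case $j=1$ is clear, so let $j\ge2$. Denote by $W_i\subset N_i$ the image of $W$. A neighborhood of $W_1$ in the flat torus $N_1$ is a Riemannian product $W_1\times I$, where $I$ is an interval. By homotopy invariance of principal bundles we identify, by induction on $i$, its preimage in $N_i$ with the bundle $W_i\times I\to W_{i-1}\times I$. After shrinking $I$, for $i\ge 2$ we may take for $\theta_i$ a global connection that on $W_i\times I$ is the pullback of any prescribed connection on $W_i\to W_{i-1}$. The metric on $W\times I$ is then a product.

The form $db$ is $T_j$-invariant and restricts to $d\chi$ on the fibers. So we may prescribe $\theta_j$ on $W$ in such a way that $d\chi\circ\theta_j=db$. Let $\xi\in\Lie(T_j)$ be orthogonal to $\ker d\chi$ and satisfy $d\chi(\xi)=1$. Then $\theta_j=\xi\,db+\theta'$, where $\theta'$ is invariant, takes values in $\ker d\chi$ and vanishes on the vector field generated by $\xi$. Since
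$$h_j(\theta_j,\theta_j)=|\xi|^2db^2+h_j(\theta',\theta'),$$
the flow of $\xi$ identifies a neighborhood of $Z$ in $W$ with the Riemannian product of $Z$ and an interval.
\end{proof}

\begin{sect}
\label{saturated}
We call a normal subgroup $K$ of a filtered lattice $\Gamma$ {\sl saturated} if all the groups $\Gamma/K\Gamma_j$ are torsion-free. In this case $\Gamma/K$ is a filtered lattice. Let $N_j(K)$ be the nilmanifold of $\Gamma/K\Gamma_{j+1}$.

The kernel of $\Lambda_j\to K\Gamma_j/K\Gamma_{j+1}$ is a direct summand of $\Lambda_j$. Choose a basis $\kappa_1,\dots,\kappa_q$ of this kernel and a complement to it. Let $\lambda_1,\dots,\lambda_q:\Lambda_j\to\Z$ be the corresponding coordinate functions. This splits $T_j$, and so expresses $N_j\to N_{j-1}$ as the fiber product of
\begin{itemize}
\item[(i)] $q$ circle bundles with Euler classes $e(\lambda_1),\dots,e(\lambda_q)$;
\item[(ii)] the pullback of $N_j(K)\to N_{j-1}(K)$ under $N_{j-1}\to N_{j-1}(K)$.
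\end{itemize}
\end{sect}

\section{Torus bundles and Taub--NUT spaces}
\label{monopoles}

\begin{sect}
\label{TN}
Let $\C^2\to\R^3$ be the Hopf map, that is, the quotient by the scalar action of $\R/\Z$. Write $r=|x|$ for $x\in\R^3$, and let $\eta$ be the standard connection over $\R^3\setminus\{0\}$, with period $1$ on the fibers. For $L>0$ the formula
$$V\,dx^2+L^2V^{-1}\eta^2,\qquad V=1+\frac{L}{4\pi r},$$
defines a smooth Ricci-flat metric on the whole of $\C^2$, the {\sl Taub--NUT metric} \cite{GH}. The generator $\zeta$ of the circle action is a Killing field. With an absolute constant $C$, we have
$$|\zeta|\le L,\qquad |\nabla\zeta|\le \frac{CL^2}{(L+r)^2},\qquad |\Rm|\le \frac{CL}{(L+r)^3}.\eqno{(1)}$$
For $L=1$ these are the usual asymptotics of the metric, and the general case follows by scaling.
\end{sect}

\begin{sect}
Let $\Sigma$ be a closed cooriented submanifold of codimension three in a manifold $B$. Let $T$ be a torus and $P$ a principal $T$-bundle on $B\setminus\Sigma$. Evaluating the Euler class of $P$ on a small $2$-sphere that links a component of $\Sigma$, we get an element of $\pi_1(T)$. We call it the {\sl charge} of that component. A primitive element of $\pi_1(T)$ will also be viewed as a circle subgroup of $T$.
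\end{sect}

\begin{prop}
\label{glue}
Let $(B,g)$ be $\eps$-Ricci-flat. Suppose that $\Sigma$ has a closed neighborhood $U$ that is the Riemannian product of $\Sigma$ and a Euclidean ball $D\subset\R^3$, and that all charges of $P$ are primitive. Let $h$ be an invariant flat metric on $T$, and let $\theta$ be a connection on $P$ over a neighborhood of a compact set $S\subset B\setminus U$.

Then there is a closed $T$-manifold $M$ containing $P$ as the complement of a submanifold of codimension four, and there are metrics $g_\ell$ on $M$ for $\ell>0$, such that
\begin{itemize}
\item[(i)] every charge, viewed as a circle in $T$, fixes the points of $M$ over the corresponding component of $\Sigma$;
\item[(ii)] $g_\ell=g+\ell^2h(\theta,\theta)$ over $S$;
\item[(iii)] $(M,g_\ell)$ is $\eps$-Ricci-flat for all sufficiently small $\ell$.
\end{itemize}
\end{prop}

\begin{proof}
The components of $\Sigma$ are treated separately, so we write as if $\Sigma$ were connected, with charge $\kappa$. Constants below may depend on all the choices made, but not on $\ell$.

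{\sl The manifold.} Put $X=\C^2\times_{\R/\Z}T$, where $\R/\Z$ is embedded in $T$ by $\kappa$. This is a smooth $T$-manifold with quotient $\R^3$. Over $\R^3\setminus\{0\}$ it is a principal bundle, of charge $\kappa$ for the appropriate orientation of $\R^3$. Its fiber over $0$ has codimension four and is fixed by $\kappa$.

Since $H^2(\Sigma\times S^2,\Z)=H^2(\Sigma,\Z)\oplus H^2(S^2,\Z)$, there is a principal $T$-bundle $P_0$ on $\Sigma$ such that $P$ is isomorphic over $U\setminus\Sigma$ to $P_0\times_TX$. Gluing in the part of $P_0\times_TX$ that lies over $U$, we obtain $M$, and (i) holds.

{\sl The metric.} Choose a connection on $P_0$, with curvature $\Omega$. Together with $\kappa\eta$ it defines a connection on $P$ over $U\setminus\Sigma$. A partition of unity gives a connection on all of $P$ that agrees with this one over $U\setminus\Sigma$ and with $\theta$ over $S$. We denote it again by $\theta$.

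Over $U\setminus\Sigma$ write $\theta=\kappa\sigma+\theta'$, where $\sigma$ is a real $1$-form and $\theta'$ takes values in $\kappa^\perp$. Let $\rho$ be the radius of $D$. Take a smooth function $\psi:[0,\rho]\to[0,1]$ that equals $1$ on $[0,\rho/2]$ and vanishes near $\rho$. Put
$$L=\ell|\kappa|_h,\qquad V=1+\frac{L\psi(r)}{4\pi r}.$$
Outside $U$ let $g_\ell=g+\ell^2h(\theta,\theta)$, and over $U$ let
$$g_\ell=g_\Sigma+V\,dx^2+L^2V^{-1}\sigma^2+\ell^2h(\theta',\theta').\eqno{(2)}$$
The two formulas agree where $V=1$.

In the region $r<\rho/2$, formula (2) is the connection metric on the bundle $P_0\times_TX\to\Sigma$. Here $X$ carries a $T$-invariant metric that is locally the product of the Taub--NUT metric and a flat one. Hence $g_\ell$ is smooth on $M$. Moreover, in this region the projection to $\Sigma$ is a Riemannian submersion with totally geodesic Ricci-flat fibers \cite[9.59]{Besse}.

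{\sl Curvature away from $\Sigma$.} Cover the complement of the region $r<\rho/4$ in $B$ by finitely many charts over which $P$ is trivial. As fiber coordinates $u$, use $\ell$ times the $h$-orthonormal linear coordinates on $T$. The coefficients of $g_\ell$ do not depend on $u$, and they differ from those of $g+du^2$ by $O(\ell)$ in the $C^2$-norm. So over this set
$$|\Ric_{g_\ell}|=|\Ric_g|+O(\ell),\qquad |\Rm_{g_\ell}|=|\Rm_g|+O(\ell).\eqno{(3)}$$

{\sl Curvature near $\Sigma$.} Let $r<\rho/2$. For $\xi\in\Lie(T)$ denote by $\xi^*$ the corresponding Killing field. Since $V\ge1$, we have $|\xi^*|\le\ell|\xi|_h$. On horizontal vectors, the O'Neill tensor of the submersion is
$$A_YY'=-\tfrac12\Omega(Y,Y')^*.$$
Because $T$ is abelian and the fibers are totally geodesic, the vertical part of $(\nabla_{Y''}A)_YY'$ is $-\frac12((\nabla_{Y''}\Omega)(Y,Y'))^*$. Both quantities are $O(\ell)$, uniformly down to $r=0$.

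For a submersion with totally geodesic fibers, the Ricci tensor is the sum of the Ricci tensors of base and fiber, of terms quadratic in $A$, and of the horizontal divergence of $A$ \cite[9.36]{Besse}. The fibers are Ricci-flat and $U$ is a product with a flat factor. Therefore the first estimate in (3) holds on all of $M$.

O'Neill's formulas for the full curvature \cite[9.28]{Besse} involve, in addition, vertical derivatives of $A$. These are controlled by the derivatives of the fields $\xi^*$ along the fibers. By (1),
$$|\Rm_{g_\ell}|\le|\Rm_g|+C\left(\ell+\frac{L^2}{(L+r)^2}+\frac{L}{(L+r)^3}\right).$$
Up to a constant factor, the volume measure of $g_\ell$ projects to $V\,d\vol_g$, where $V=1$ outside $U$. Now $V\to1$ in $L^1(B)$, and
$$\int_0^\rho\left(\frac{L^2}{(L+r)^2}+\frac{L}{(L+r)^3}\right)\left(1+\frac Lr\right)r^2\,dr=O(L|\log L|).$$
So the mean value of $|\Rm_{g_\ell}|$ exceeds that of $|\Rm_g|$ by at most $o(1)$.

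{\sl The diameter.} Fix a small $\delta>0$, and let $B_\delta$ be the complement of the region $r<\delta$. Choose a finite subset of $B_\delta$ that is $\delta$-dense for the intrinsic metric of $B_\delta$. By general position, any two of its points are joined in $B\setminus\Sigma$ by a path of length less than $\diam(B)+\delta$.

Over compact subsets of $B\setminus\Sigma$, horizontal lifting multiplies lengths by $1+O(\ell)$. The $T$-orbits have diameter $O(\ell)$. Finally, every point of $M$ is within
$$\int_0^\delta\sqrt V\,dr\le\delta+O(\sqrt\ell)$$
of the preimage of $B_\delta$. It follows that $\limsup_{\ell\to0}\diam(M,g_\ell)\le\diam(B)+5\delta$.

The three inequalities that define $\eps$-Ricci-flatness are strict, so (iii) follows.
\end{proof}

\section{Kummer surfaces and nilpotent groups}
\label{kummer}

\begin{sect}
\label{K3}
We recall the classical Kummer construction \cite{Page}. Give $\TT^4$ a multiple of the standard metric, with diameter $1/2$. Replace small neighborhoods of the sixteen singular points of $\TT^4/\{\pm1\}$ by copies of the Eguchi--Hanson space $T^*S^2$ \cite{EH}, scaled by a factor $\tau$, using cutoff functions on fixed small annuli. Call the result $M_0$.

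The Eguchi--Hanson metric is Ricci-flat, and it differs from the flat cone by $O(r^{-4})$, with corresponding decay of derivatives. Hence $\max|\Ric|=O(\tau^4)$ and $\int|\Rm|=O(\tau^2)$ on $M_0$. So $M_0$ is $\eps$-Ricci-flat when $\tau$ is small.

The image of $\{1/4\}\times\TT^3$ has a flat neighborhood $[-a_0,a_0]\times\TT^3$ in $M_0$, and it cuts $M_0$ into halves $M_0^-$ and $M_0^+$. Each half is obtained by resolving the singularities of $(I\times\TT^3)/\{\pm1\}$, where $I$ is an interval. The group $\Z^3\rtimes\{\pm1\}$ is generated by elements that have fixed points on $I\times\R^3$, so this quotient is simply connected \cite{Armstrong}. Since $T^*S^2$ is simply connected, van Kampen's theorem shows that $M_0^\pm$ are simply connected too.
\end{sect}

\begin{thm}
\label{halves}
Let $\Gamma$ be an admissible filtered lattice with saturated normal subgroups $K^+$ and $K^-$. For every $\eps>0$ there is an $\eps$-Ricci-flat manifold $M$ with
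$$\dim M=h(\Gamma)+4,\qquad \pi_1(M)\cong\Gamma/K^+K^-.$$
\end{thm}

\begin{proof}
Put $F_j=\TT^3\times N_j$ and $N_j^\pm=N_j(K^\pm)$. Choose numbers $a_0>a_1>\dots>a_c>0$, where $a_0$ is as in Sect.~\ref{K3}.

{\sl Choice of walls.} We first fix all the loci where degenerations will occur. For each $j$, apply Sect.~\ref{saturated} to $K^+$, obtaining $\kappa_1,\dots,\kappa_q\in\Lambda_j$ and $\lambda_1,\dots,\lambda_q$. For each $i$, write the pullback of $e(\lambda_i)$ to $F_{j-1}$ as a {\sl nonempty} sum
$$\sum_w\,[Z_w].\eqno{(4)}$$
Here each $Z_w$ is either $\TT^3\times Z$ with $Z\subset N_{j-1}$ straight, or $\TT^1\times N_{j-1}$ with $\TT^1\subset\TT^3$ a coordinate circle. This is possible because $\Gamma$ is admissible and because we may add two copies of $\TT^1\times N_{j-1}$ with opposite coorientations.

We call the summands $w$ {\sl walls of level $j$}, and assign to each of them a number $t_w\in(a_j,a_{j-1})$. We do the same for $K^-$, with numbers in $(-a_{j-1},-a_j)$. All the numbers $t_w$ are chosen distinct. Surround them by pairwise disjoint closed intervals $J_w$ contained in the same open intervals.

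For a wall $w$ of level $j$, Lemma \ref{product} provides connections $\theta^w_1,\dots,\theta^w_{j-1}$. If $Z_w=\TT^1\times N_{j-1}$, we take arbitrary connections. In both cases, for all positive $\ell_i$, the submanifold $\{t_w\}\times Z_w\subset J_w\times F_{j-1}$ has a neighborhood that is its product with a Euclidean $3$-ball in the metric
$$dt^2+g_{\TT^3}+\sum_{i=1}^{k}\ell_i^2\,h_i(\theta_i^w,\theta_i^w)\eqno{(5)}$$
with $k=j-1$.

{\sl The induction.} We construct numbers $\ell_j>0$ and $\eps$-Ricci-flat manifolds $M_j$ with the following properties.
\begin{itemize}
\item[(a)] $M_j$ contains $[-a_j,a_j]\times F_j$, and $\{0\}\times F_j$ is a hypersurface that cuts $M_j$ into connected halves $M_j^-$ and $M_j^+$.
\item[(b)] There are isomorphisms $\pi_1(M_j^\pm)\cong\pi_1(N_j^\pm)$ under which the inclusions $\{0\}\times F_j\subset M_j^\pm$ induce the same homomorphisms as the projections $F_j\to N_j^\pm$.
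\item[(c)] For every wall $w$ of level greater than $j$, the metric on $J_w\times F_j$ is given by (5) with $k=j$.
\end{itemize}
For $j=0$ this is Sect.~\ref{K3}. Suppose that $M_{j-1}$ is given. Let $\Sigma\subset M_{j-1}$ be the union of the submanifolds $\{t_w\}\times Z_w$ over all walls of level $j$.

{\sl The bundle.} We define a principal $T_j$-bundle $P^+$ on $M_{j-1}^+\setminus\Sigma$, factor by factor, following Sect.~\ref{saturated}.

Since $N_{j-1}^+$ is aspherical, (b) implies that the projection $[0,a_{j-1}]\times F_{j-1}\to N_{j-1}^+$ extends to a smooth map
$$\varphi:M_{j-1}^+\to N_{j-1}^+$$
that is an isomorphism on $\pi_1$. Let $E$ be the pullback of $N_j^+\to N_{j-1}^+$ under $\varphi$, restricted to $M_{j-1}^+\setminus\Sigma$.

For a wall $w$ of level $j$ with $t_w>0$, the set $[0,t_w)\times Z_w$ is a properly embedded cooriented submanifold of codimension two in $M_{j-1}^+\setminus\Sigma$. For $1\le i\le q$, let $E_i$ be the circle bundle with Euler class
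$$\sum_w\big[\,[0,t_w)\times Z_w\,\big],$$
the sum being over the walls that occur in (4). Over $[0,a_j]\times F_{j-1}$ this class is the pullback of $e(\lambda_i)$. The charge of $E_i$ is $\pm1$ at the walls that occur in (4), and $0$ at the other walls.

Let $P^+$ be the fiber product of $E_1,\dots,E_q$ and $E$. Its charges are $\pm\kappa_1,\dots,\pm\kappa_q$, and every $\kappa_i$ occurs, up to sign. Over $[0,a_j]\times F_{j-1}$ we identify $P^+$ with $[0,a_j]\times F_j$, by Sect.~\ref{saturated}.

Construct $P^-$ in the same way, and glue the two bundles along $\{0\}\times F_j$. We get a principal $T_j$-bundle $P$ on $M_{j-1}\setminus\Sigma$ with primitive charges.

{\sl The metric.} By (c), the submanifold $\Sigma$ has a product neighborhood as in Proposition \ref{glue}. We take this neighborhood inside the union of the sets $J_w\times F_{j-1}$ for the walls of level $j$. Let $S$ be the union of the sets $J_w\times F_{j-1}$ for the walls of level greater than $j$, and prescribe the connection $\theta_j^w$ near each of them. Proposition \ref{glue}, with $h=h_j$ and a sufficiently small $\ell=\ell_j$, gives an $\eps$-Ricci-flat manifold $M_j$ that satisfies (a) and (c).

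{\sl The fundamental group.} Removing a submanifold of codimension at least three does not change $\pi_1$. Thus $\pi_1(P^+)=\pi_1(M_j^+)$, and the restriction of $\varphi$ to $M_{j-1}^+\setminus\Sigma$ is still an isomorphism on $\pi_1$.

The fundamental group of the fiber of $N_j^+\to N_{j-1}^+$ injects into $\pi_1(N_j^+)$. Comparing homotopy exact sequences, we see that $E\to N_j^+$ is an isomorphism on $\pi_1$.

The homomorphism $\pi_1(P^+)\to\pi_1(E)$ is surjective, and its kernel is generated by orbits of the circles $\kappa_1,\dots,\kappa_q$. Each of these circles has a fixed point in $M_j^+$, so its orbits are null-homotopic there. Hence
$$\pi_1(M_j^+)=\pi_1(P^+)\cong\pi_1(E)\cong\pi_1(N_j^+).$$
The composite $\{0\}\times F_j\to P^+\to E\to N_j^+$ is the projection. The same argument applies to $M_j^-$. This proves (b) and completes the induction.

Finally, put $M=M_c$. Its dimension is $h(\Gamma)+4$. By (b) and van Kampen's theorem, $\pi_1(M)$ is the pushout of the two surjections
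$$\Gamma/K^-\longleftarrow\Z^3\times\Gamma\longrightarrow\Gamma/K^+,$$
that is, $\Gamma/K^+K^-$.
\end{proof}

\section{Proof of main results}
\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{presentation} below provides an admissible filtered lattice $\Gamma$ and an integer $N(r,c)$, both depending only on $r$ and $c$. Put $n(r,c)=h(\Gamma)+4$.

By the same proposition, $G$ embeds in a finite group $Q=\Gamma/K^+K^-$ with $K^\pm$ saturated. Apply Theorem \ref{halves} with $\eps/(4|Q|^2)$ in place of $\eps$. By Remark \ref{cover}, the covering that corresponds to $G\subset Q$ is $\eps$-Ricci-flat after rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By Remark \ref{classTwo} and Theorem \ref{halves}, it suffices to present each group as $\Gamma/K^+K^-$ with $c=2$ and $K^\pm$ saturated.

(i) Let $H$ be the integral Heisenberg group, with center $Z(H)$. Put
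$$\Gamma=\{(u,v)\in H\times H\mid u\equiv v \bmod m\},\qquad \Gamma_2=\Gamma\cap(Z(H)\times Z(H)).$$
This is a filtered lattice with $h(\Gamma)=6$. Both projections map $\Gamma$ onto $H$ and $\Gamma_2$ onto $Z(H)$, so their kernels $K^\pm$ are saturated. The product $K^+K^-$ consists of the pairs with $u\equiv v\equiv1\bmod m$. Hence $\Gamma/K^+K^-\cong\HH_m$.

(ii) Write the group as $F^0/R$, where $F^0$ is the free nilpotent group of class two on $x_1,\dots,x_r$. Since $F^0$ has a series with $s=r(r+1)/2$ cyclic factors, $R$ is generated by $s$ elements $w_1,\dots,w_s$.

Let $\Gamma$ be the free nilpotent group of class two on $x_1,\dots,x_r,y_1,\dots,y_s$, with its lower central series. Let $K^+$ and $K^-$ be the kernels of the retractions $\Gamma\to F^0$ given by $y_i\mapsto1$ and by $y_i\mapsto w_i$, respectively. Both are saturated. They are normally generated by the $y_i$ and by the $y_iw_i^{-1}$, respectively. Hence $\Gamma/K^+K^-\cong F^0/R$.
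\end{proof}

\section{Group theory}
\label{group}

\begin{sect}
\label{free}
Let $\f=\f_1\oplus\dots\oplus\f_c$ be the free metabelian nilpotent Lie algebra of class $c$ over $\Q$ on generators $e_1,\dots,e_k$. We view $\f$ also as a group, by the Baker--Campbell--Hausdorff formula. The subgroup generated by the $e_i$ is the free metabelian nilpotent group of class $c$. Indeed, the latter group is torsion-free \cite{Chen}, and $\f$ is its rational Malcev completion.

Consider the metabelian Lie algebra with basis $X,Y_1,\dots,Y_c$ whose only nonzero brackets of basis vectors are, up to antisymmetry, $[X,Y_j]=Y_{j+1}$ for $j<c$. Given $\alpha,\beta\in\f_1^*$, map $\f$ to this algebra by
$$v\mapsto\alpha(v)X+\beta(v)Y_1\qquad(v\in\f_1).$$
The coefficient of $Y_j$ is a linear form $\mu_j=\mu_j(\alpha,\beta)\in\f_j^*$. As left-invariant differential forms, these satisfy
$$\mu_1=\beta,\qquad d\mu_{j+1}=-\alpha\wedge\mu_j.\eqno{(6)}$$
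\end{sect}

The next lemma is a form of the Magnus embedding.

\begin{lem}
\label{span}
Let $2\le j\le c$. The form $\mu_j(\alpha,\beta)$ is nonzero exactly when $\alpha$ and $\beta$ are linearly independent, and these forms span $\f_j^*$.
\end{lem}

\begin{proof}
Put $\alpha_i=\alpha(e_i)$ and $\beta_i=\beta(e_i)$. The value of $\mu_j$ on the monomial $[e_{i_j},[\dots,[e_{i_2},e_{i_1}]\dots]]$ is
$$\alpha_{i_j}\cdots\alpha_{i_3}\,(\alpha_{i_2}\beta_{i_1}-\alpha_{i_1}\beta_{i_2}).\eqno{(7)}$$
This gives the first assertion.

By the Jacobi and metabelian identities, $\f_j$ is spanned by the monomials with $i_1>i_2\le i_3\le\dots\le i_j$. The corresponding polynomials (7) are linearly independent. Indeed, each has exactly one term in which the index of $\beta$ exceeds the least index of $\alpha$, and this term determines $i_1,\dots,i_j$. So no nonzero element of $\f_j$ is annihilated by all the forms $\mu_j(\alpha,\beta)$.
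\end{proof}

Let $L_j\subset\f_j$ be the $\Z$-span of the Lie monomials of degree $j$ in the generators.

\begin{lem}
\label{lattice}
There are positive integers $d_1=1,d_2,\dots,d_c$ such that
$$\Gamma=\bigoplus_{i=1}^cd_i^{-1}L_i,\qquad \Gamma_j=\bigoplus_{i\ge j}d_i^{-1}L_i$$
is a subgroup of $\f$ and an admissible filtered lattice.
\end{lem}

\begin{proof}
Suppose that $d_1,\dots,d_j$ have been chosen, so that $\Gamma/\Gamma_{j+1}$ and its nilmanifold $N_j$ are defined.

We first show that, for independent $\alpha,\beta\in\f_1^*$, the de Rham class of $\alpha\wedge\mu_j$ on $N_j$ is a rational multiple of the class of a straight submanifold. For $j=1$ this is clear. Let $j\ge2$, and rescale $\alpha$ so that $\alpha(L_1)=\Z$. Then $\alpha$ is the differential of a fibration $N_j\to N_1\to\R/\Z$, whose zero fiber $W$ is the preimage of a codimension one subtorus.

By (6), the form $\mu_j$ is a rational character of the Lie subalgebra $\ker\alpha$. So it is closed on $W$ and has rational periods there. Hence $q\mu_j|_W=db$ for some positive integer $q$ and some $b:W\to\R/\Z$. Since $\mu_j$ is nonzero on $\f_j$, the function $b$ transforms under $T_j$ by a nontrivial character. Thus $Z=b^{-1}(0)$ is straight.

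For every closed left-invariant form $\omega$ of degree $\dim N_j-2$ we have
$$\int_Z\omega=\pm q\int_W\mu_j\wedge\omega=\pm q\int_{N_j}\alpha\wedge\mu_j\wedge\omega.$$
For the last equality, note that left-invariant forms of degree $\dim N_j-1$ on a nilmanifold are closed. Therefore $\mu_j\wedge\omega$ has the same integral over all fibers of $N_j\to\R/\Z$. By Nomizu's theorem \cite{Nomizu}, left-invariant forms compute the real cohomology of $N_j$. So $[Z]=\pm q[\alpha\wedge\mu_j]$, as claimed.

Now we choose $d_{j+1}$. The degree $j+1$ component of the group law of $\f$ is the sum of the degree $j+1$ components of the arguments and of a rational polynomial in their lower components. So for every sufficiently divisible $d_{j+1}$, the set $\bigoplus_{i\le j+1}d_i^{-1}L_i$ is a subgroup modulo degrees greater than $j+1$.

For $\lambda:d_{j+1}^{-1}L_{j+1}\to\Z$, the left-invariant form $\lambda$ is a connection on the associated circle bundle. The real Euler class is therefore $\pm[d\lambda]$. By Lemma \ref{span}, formula (6) and the claim above, this is a rational combination of classes of straight submanifolds.

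Clearing denominators and the torsion of $H^2(N_j,\Z)$, we find an integer $a>0$ such that $a\,e(\lambda)$ is a sum of classes of straight submanifolds for every $\lambda$. Replacing $d_{j+1}$ by $a\,d_{j+1}$ divides the bundle $N_{j+1}\to N_j$ by the $a$-torsion of $T_{j+1}$, which multiplies its Euler classes by $a$. This completes the induction.
\end{proof}

\begin{prop}
\label{presentation}
For all $r,c$ there are an admissible filtered lattice $\Gamma$ and a positive integer $N(r,c)$ such that every group $G$ as in Theorem \ref{main} is a direct factor of a finite group $\Gamma/K^+K^-$, where $K^\pm$ are saturated normal subgroups.
\end{prop}

\begin{proof}
Let $\f^0$ be the free metabelian nilpotent Lie algebra of class $c$ on $x_1,\dots,x_r$, and let $s=\dim\f^0$. Let $\f\supset\f^0$ be the corresponding free algebra on $x_1,\dots,x_r,y_1,\dots,y_s$. Denote by $F^0\subset F$ the groups generated by these two sets of generators.

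Take $\Gamma\subset\f$ from Lemma \ref{lattice}, and put $\Gamma^0=\Gamma\cap\f^0$. The groups $F$ and $F^0$ have finite index in $\Gamma$ and $\Gamma^0$, respectively. Put
$$d=d_1\cdots d_c,\qquad N(r,c)=d\cdot[\Gamma:F]\cdot[\Gamma^0:F^0].$$

Write $G=F^0/R$. The group $F^0$ has a series with $s$ cyclic factors, so $R$ is generated by $s$ elements $w_1,\dots,w_s$. Define retractions of Lie algebras, and hence of groups, $\rho^\pm:\f\to\f^0$ by
$$\rho^+(y_i)=0,\qquad \rho^-(y_i)=d^2w_i.$$
In group notation, $\rho^-(y_i)=w_i^{d^2}$.

Let $L^0$ be the Lie ring generated over $\Z$ by the $x_i$. Since $d\,\Gamma^0\subset L^0$, we have $\rho^\pm(y_i)\in dL^0$. So $\rho^\pm$ send every Lie monomial that involves some $y_i$ into $dL^0$, and they fix the remaining monomials. It follows that $\rho^\pm$ retract $\Gamma$ onto $\Gamma^0$ and $\Gamma_j$ onto $\Gamma^0\cap\Gamma_j$.

Let $K^\pm$ be the kernels of $\rho^\pm$ in $\Gamma$. They are saturated, because $\Gamma/K^\pm\Gamma_j\cong\Gamma^0/(\Gamma^0\cap\Gamma_j)$ is torsion-free.

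The group $Q=\Gamma/K^+K^-$ is a quotient of $\Gamma^0$ in which $w_i^{d^2}=1$ for all $i$. The image of $R$ in $Q$ has finite index. This image is a nilpotent group generated by finitely many torsion elements, so it is finite. Hence $Q$ is finite.

Let $p$ be a prime that does not divide $N(r,c)$, and let $P$ be a finite $p$-group. Since $\Gamma=K^\pm\rtimes\Gamma^0$, we have
$$\Hom(Q,P)=\{u\in\Hom(\Gamma^0,P)\mid u\rho^+=u\rho^-\text{ on }\Gamma\}.$$
A finitely generated nilpotent group and a subgroup of finite index prime to $p$ have the same pro-$p$ completion. So in this formula we may replace $\Gamma^0$ and $\Gamma$ by $F^0$ and $F$. As $p$ does not divide $d$, we obtain
$$\Hom(Q,P)=\{u\in\Hom(F^0,P)\mid u(w_i)^{d^2}=1\text{ for all }i\}=\Hom(G,P),$$
naturally in $P$.

Therefore the finite nilpotent groups $Q$ and $G$ have isomorphic Sylow $p$-subgroups for every $p$ that does not divide $N(r,c)$. The order of $G$ is prime to $N(r,c)$, so $G$ is a direct factor of $Q$.
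\end{proof}

\end{document}
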